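\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thm2}{Theorem}
\newtheorem*{conj2}{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\mfr}[1]{\mathfrak{#1}}
\newcommand{\Qla}{\overline{\mathbb{Q}}_\ell}
\newcommand{\LG}{{}^LG}
\newcommand{\LM}{{}^LM}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hg}{\widehat{\mathfrak{g}}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Hck}{\mathrm{Hck}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Par}{\mathrm{Par}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\CT}{\mathrm{CT}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\cusp}{\mathrm{cusp}}
\newcommand{\spec}{\mathrm{spec}}
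\newcommand{\act}{\mathrm{act}}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Gys}{Gys}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}

\title{Constant terms and the $L$-parameters of cuspidal sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that geometric constant terms and Eisenstein series on $\Bun_G$ commute exactly with the spectral Bernstein center. We then prove that, modulo the center, the centralizer of the parameter of a cuspidal sheaf acts on its Vogan variety with finite kernel. This establishes the conjectural characterization of supercuspidal $L$-parameters by constant terms, due to Takaya and to Hamann--Hansen--Scholze, at all generic parameters, for every quasi-split group and every residual characteristic. The main tool is an Atiyah class built from a localized Chern class on the Hecke stack.
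\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fargues and Scholze \cite{FS21} recast the local Langlands correspondence as a geometric Langlands correspondence on the Fargues--Fontaine curve. In their framework, Jacquet modules are replaced by geometric constant terms, which are expected to detect the parabolic subgroups through which an $L$-parameter factors. We prove a large part of this expectation for arbitrary quasi-split groups.

Let $G$ be a quasi-split connected reductive group over a non-archimedean local field $E$ with residue field $\mathbb{F}_q$, and let $\Lambda$ be a $\mathbb{Z}_\ell[\sqrt q]$-algebra with $\ell\nmid q$. A parabolic subgroup $P=MU$ gives a correspondence
\[
\Bun_G\xleftarrow{\ \mfr p\ }\Bun_P\xrightarrow{\ \mfr q\ }\Bun_M,
\]
and hence normalized functors $\Eis_P$ and $\CT_P$ between $\cl D(\Bun_M,\Lambda)$ and $\cl D(\Bun_G,\Lambda)$. The second adjointness says that $\Eis_P$ is left adjoint to $\CT_{\overline P}$. It was proved by Takaya \cite{Tak24} for torsion coefficients and independently by Hamann, Hansen and Scholze \cite{HHS24}, who treat general $\Lambda$.

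Takaya also showed that, on objects with quasicompact support, $\Eis_P$ commutes with the spectral Bernstein center $\cl Z^\spec(G,\Lambda)$ on the graded pieces of a finite filtration \cite[Theorem 2]{Tak24}. We remove both the filtration and the support condition. Write $f^M\in\cl Z^\spec(M,\Lambda)$ for the restriction of $f\in\cl Z^\spec(G,\Lambda)$, and $f_A$ for the action of $f$ on an object $A$.

\begin{thm2}[Theorem \ref{thm:center}]\label{A}
Suppose that the order of $\pi_0(Z(G))$ is invertible in $\Lambda$. For all $f\in\cl Z^\spec(G,\Lambda)$, $A\in\cl D(\Bun_G,\Lambda)$ and $B\in\cl D(\Bun_M,\Lambda)$, we have
\[
\CT_P(f_A)=f^M_{\CT_P(A)},\qquad \Eis_P(f^M_B)=f_{\Eis_P(B)}.
\]
\end{thm2}

We deduce this from a filtration on $\CT_P\circ T_V$, where $T_V$ is a Hecke operator with any number of legs (Theorem \ref{thm:hecke}). It gives \cite[Conjecture 1.5.2]{Han24} for the filtration of $V$ by weights. The method is that of Braverman--Gaitsgory \cite{BG02}, which Hamann \cite{Ham22} adapted to Borel subgroups in the present setting. Compatibility with Hecke operators is announced in \cite{HHS24} for a sequel, and we claim no priority for it. An analogue of Theorem \ref{A} for global shtukas is due to Xue \cite{Xue20}.

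Our main result concerns $\Lambda=\Qla$. A sheaf is \emph{cuspidal} if it is killed by $\CT_P$ for all proper $P$. We call an irreducible smooth representation $\pi$ of $G_b(E)$, with $b$ basic, \emph{geometrically cuspidal} if $i^b_!\pi$ is cuspidal. This holds when the Fargues--Scholze parameter of $\pi$ is supercuspidal. The converse is \cite[Conjecture 1]{Tak24}, and is also conjectured in \cite[\S1.3]{HHS24}.

\begin{conj2}
The Fargues--Scholze parameter of a geometrically cuspidal representation is supercuspidal.
\end{conj2}

For a semisimple parameter $\lambda$, let $S_\lambda$ be its centralizer in $\hG$ and put
\[
\mfr v_\lambda=\{N\in\hg:\Ad\lambda(w)N=|w|N\ \text{for all }w\in W_E\},\qquad
\mfr c_\lambda=\{C\in\Lie S_\lambda:[C,\mfr v_\lambda]=0\}.
\]
The space $\mfr v_\lambda$ is the Vogan variety of $\lambda$. We call $\lambda$ \emph{generic} if $\mfr v_\lambda=0$, that is, if $L(s,\Ad\circ\lambda)$ has no pole at $s=1$. The algebra $\mfr c_\lambda$ contains $\mfr z=\Lie Z(\hG)^\Gamma$, and $\lambda$ is supercuspidal exactly when $\Lie S_\lambda=\mfr z$.

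\begin{thm2}\label{B}
If $\pi$ is geometrically cuspidal with Fargues--Scholze parameter $\lambda$, then $\mfr c_\lambda=\mfr z$. In particular, the conjecture holds whenever $\lambda$ is generic.
\end{thm2}

There is no assumption on $G$ beyond quasi-splitness, and none on $E$. The theorem has three consequences (Corollary \ref{cor:main}). The cuspidal support of a generic parameter can be read off from constant terms. Each connected component of the stack $\Par_\LG$ of $L$-parameters has, up to central twists, only finitely many semisimple parameters at which the conjecture could fail. A component containing no discrete parameter carries no cuspidal sheaf.

We do not prove the whole conjecture for general $G$. For example, Theorem \ref{B} does not exclude the semisimplification of the Steinberg parameter. We do obtain the whole conjecture for $\mathrm{GL}_n$ and for groups with a well-understood local Langlands correspondence (Proposition \ref{prop:classical}).

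As far as we know, earlier results toward the conjecture are conditional and restricted to groups of this last kind. Takaya treats $\mathrm{GL}_n$ and $\mathrm{GSp}_4$ assuming compatibility with Hecke operators. Hansen and Mann \cite{HM26} prove the categorical correspondence for $\mathrm{GL}_n$ and many classical groups assuming a compatibility of Whittaker coefficients with Eisenstein series. Castro's study of generic parameters \cite{Cas26} assumes that compatibility as well. In other directions, Cotner and Feng \cite{CF26} determine which of Yu's supercuspidal representations have supercuspidal parameter, and Bertoloni Meli and Koshikawa \cite{BMK26} classify the coherent sheaves that should correspond to supercuspidal representations.

The idea of the proof is as follows. Through the Atiyah class, a vector field on $\Par_\LG$ gives an operator of degree one on coherent sheaves. We construct the corresponding operator directly on $\Bun_G$. Its commutator with a Hecke operator is the derivative of the Weil group action along the vector field. For semisimple $G$ the cuspidal category is semisimple, and this forces the operator to vanish on it. Hence the vector field is trivial at the parameters of cuspidal sheaves, and we apply this to the vector fields coming from $\mfr c_\lambda$.

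The construction is modeled on the derived Satake equivalence \cite{BF08}, its use in \cite[\S12]{AG15}, and Beraldo's description of the chiral homology of the spherical category \cite{Ber19}. We use none of these results, since the one class that we need can be built by hand.

\subsection{The structure of the paper}
Section \ref{sec:hecke} treats Hecke operators and proves Theorem \ref{A}. In Section \ref{sec:cusp} we construct the Atiyah class, prove Theorem \ref{B} and derive its consequences.

\subsection*{Notation}
All $v$-stacks are over $\ast=\operatorname{Spd}\overline{\mathbb F}_q$. We write $\Gamma$, $W_E$ and $I_E$ for the Galois, Weil and inertia groups, and fix a Frobenius element $\Fr\in W_E$. We take $\LG=\hG\rtimes Q$ for a finite quotient $Q$ of $W_E$. We abbreviate $\Div^1$ to $\Div$, and $\Lambda(1)$ on $\Div$ is the cyclotomic character. The sum of the roots in $U$ is $2\rho_U$, also viewed as a cocharacter of $Z(\widehat M)^\Gamma$.

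\section{Hecke operators and constant terms}\label{sec:hecke}

\subsection{Sheaves and Hecke operators}
We use the sheaf theory of \cite{HHS24}, which is the motivic six-functor formalism of \cite{Sch25} base changed along the \'etale realization. It satisfies excision, and on $\Bun_G$ it gives the category $\cl D_{\mathrm{lis}}$ of \cite{FS21}. The following results of \cite{FS21} are carried over to this formalism in \cite{Sch25}.

\begin{enumerate}
\item The map $\Div\to\ast$ is proper and cohomologically smooth of dimension one.

\item For a finite set $I$ and $V\in\Rep(\LG^I)$, there is a Satake sheaf $\cl S_V$ on the local Hecke stack, universally locally acyclic (ULA) over $\Div^I$. The functor $V\mapsto\cl S_V$ is fully faithful, monoidal for convolution, and compatible with restriction to diagonals \cite[Chapter VI]{FS21}.

\item Let $h_1\colon\Hck^I_G\to\Bun_G$ and $h_2\colon\Hck^I_G\to\Bun_G\times\Div^I$ be the projections from the global Hecke stack. The functor $T_V=h_{2!}(h_1^*(-)\otimes\cl S_V)$ takes values in the full stable subcategory of $W_E^I$-equivariant objects of $\cl D(\Bun_G,\Lambda)$. On underlying objects it preserves compactness and has $T_{V^\vee}$ as left and right adjoint \cite[\S IX.2]{FS21}.

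\item For $\Lambda=\Qla$, there is an action $(\cl V,A)\mapsto\cl V*A$ of $\operatorname{Perf}(\Par_\LG)$ on compact objects. The Hecke action is recovered from it, functorially in $I$, by letting $V$ act through the associated $W_E^I$-equivariant vector bundle \cite[\S X.1]{FS21}.
\end{enumerate}

We measure relative positions by identifying the fibers of $h_1$ with the affine Grassmannian. The opposite convention changes the action by the Chevalley involution, which does not affect Theorems \ref{A} and \ref{B}.

By \cite{HI24}, the complex $\mfr q^!\Lambda$ has a square root $\mfr q^*\delta$. Here $\delta$ is pulled back along $\det\Lie U\colon\Bun_M\to\Bun_{\Gm}$ from the character $|\cdot|^{1/2}$, with a shift linear in the degree. By definition,
\[
\CT_P(A)=\mfr q_!(\mfr p^*A\otimes\mfr q^*\delta),\qquad \Eis_P(B)=\mfr p_!\mfr q^*(B\otimes\delta).
\]
We keep the same notation after base change to $\Div^I$.

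\subsection{A filtration}
Let $n$ be the locally constant function on $\Hck^I_M$ whose value at a modification of total type $\nu$ is $\langle2\rho_U,\nu\rangle$. For $V\in\Rep(\LG^I)$, let $V_m\in\Rep(\LM^I)$ be its weight $m$ subspace for the diagonal action of $2\rho_U$. Then $\cl S^M_{V_m}$ is the part of $\cl S^M_V$ on the locus $n=m$. Consider the natural maps
\[
\Hck^I_G\xleftarrow{\ s\ }\Hck^I_P\xrightarrow{\ r\ }\Bun_P\times_{\Bun_M,h_1}\Hck^I_M\xrightarrow{\ \mfr q'\ }\Hck^I_M,
\]
and put $\cl L=h_2^*\delta\otimes h_1^*\delta^{-1}$ on $\Hck^I_M$.

\begin{lem}\label{lem:kernel}
There is an isomorphism $r_!s^*\cl S_V\otimes\mfr q'^*\cl L\cong\mfr q'^*\cl S^M_V$. It is natural in $V$, compatible with restriction to diagonals, and tautological when $\hG^I$ acts trivially on $V$.
\end{lem}

\begin{proof}
By Beauville--Laszlo gluing, $r$ is a twisted form of $\Gr_P\to\Gr_M$. So $r_!s^*\cl S_V$ is pulled back from the local constant term of $\cl S_V$. By \cite[Propositions VI.7.13 and VI.9.6, \S IX.7.1]{FS21}, this constant term becomes $\cl S^M_V$, with the stated compatibilities, after tensoring with $\boxtimes_i\Lambda(n_i/2)[n_i]$. Here $n_i$ is the contribution of the $i$-th leg to $n$. It remains to identify this twist with $\cl L$, and we may assume that $U\ne1$.

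The object $\delta$ comes from a multiplicative object on $\Bun_{\Gm}$. Hence $\cl L\cong\boxtimes_i\chi^{\otimes n_i}$, compatibly with diagonals, for an invertible object $\chi$ on $\Div$. By class field theory, $\chi=\Lambda(\pm\frac12)[\pm1]$.

To fix the signs, take a cocharacter $\nu$ of $Z(M)$ over $E$ that is positive on the roots in $U$, and put $m=\langle2\rho_U,\nu\rangle>0$. Consider the one-legged modifications of $P$-bundles that have type $\nu$ for $M$ and are bounded by $\nu$ for $G$. On this locus, $h_2$ is an isomorphism onto $\Bun_P\times\Div$. The other projection to $\Bun_P\times\Div$ is an iterated affine bundle of dimension $m$, whose fiber is the open cell of $\Gr_{G,\nu}$. Comparing relative dualizing complexes over $\Bun_M\times\Div$ gives $\chi^{\otimes2m}\cong\Lambda(m)[2m]$. Therefore $\chi=\Lambda(\frac12)[1]$.
\end{proof}

\begin{thm}\label{thm:hecke}
For $V\in\Rep(\LG^I)$, the functor $\CT_P\circ T_V$ has a finite increasing $W_E^I$-equivariant filtration with
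\[
\gr_m(\CT_P\circ T_V)\cong T_{V_m}\circ\CT_P.
\]
The filtration and these isomorphisms are natural in $V$ and compatible with restriction to diagonals.
\end{thm}

\begin{proof}
Put $Z=\Hck^I_G\times_{h_2,\Bun_G}\Bun_P$. By base change, $\CT_PT_V(A)$ is the $!$-pushforward of $h_1^*A\otimes\cl S_V\otimes\mfr q^*\delta$ from $Z$ to $\Bun_M\times\Div^I$.

By \cite[Proposition VI.3.1]{FS21}, the map $\Hck^I_P\to Z$ is bijective on geometric points. Over the support of $\cl S_V$, it identifies the loci $n=m$ with finitely many locally closed strata, and the union of the strata with $n\le m$ is open. Define $\Fil_m$ by restriction to this open substack and extension by zero.

By excision, $\gr_m$ is the $!$-pushforward along $h_2\circ\mfr q'\circ r$ of
\[
h_1^*\mfr p^*A\otimes s^*\cl S_V\otimes r^*\mfr q'^*(h_1^*\delta\otimes\cl L),
\]
restricted to $n=m$. Every factor except $s^*\cl S_V$ is pulled back along $r$. Apply the projection formula for $r$, then Lemma \ref{lem:kernel}, then the projection formula and base change for $\mfr q'$. The result is
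\[
h_{2!}\bigl(h_1^*\CT_P(A)\otimes\cl S^M_{V_m}\bigr)=T_{V_m}\CT_P(A).
\]
Each step is natural in $V$ and commutes with base change in $\Div^I$. The graded pieces are equivariant objects, so the same is true of each $\Fil_m$.
\end{proof}

\begin{cor}\label{cor:eis}
The functor $T_V\circ\Eis_P$ has a finite decreasing filtration, stable under $W_E^I$, with graded pieces $\Eis_P\circ T_{V_m}$.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:hecke} to $\overline P$ and $V^\vee$. By second adjointness \cite[Theorem 1.2.1]{HHS24}, the graded pieces have left adjoints, and hence so do the steps of the filtration. Now pass to left adjoints.
\end{proof}

\subsection{The spectral Bernstein center}
An excursion datum consists of $V\in\Rep(\LG^I)$, vectors $\alpha\in V$ and $\beta\in V^\vee$ fixed by the diagonal $\hG$, and $\gamma\in W_E^I$. It acts on $A$ by the composite
\[
A\xrightarrow{\alpha}T_VA\xrightarrow{\gamma}T_VA\xrightarrow{\beta}A.
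\]
Restricting $V$ to $\LM^I$ gives an excursion datum for $M$.

\begin{thm}\label{thm:center}
For every $\Lambda$, the identities of Theorem \ref{A} hold when $f$ is an excursion datum. If the order of $\pi_0(Z(G))$ is invertible in $\Lambda$, they hold for all $f\in\cl Z^\spec(G,\Lambda)$.
\end{thm}

\begin{proof}
Let $f=(V,\alpha,\beta,\gamma)$. The map $\alpha$ comes from a morphism of representations of the diagonal $\LG$ whose source has trivial $\hG$-action, and dually for $\beta$. So Theorem \ref{thm:hecke} shows that
\[
\CT_PA\xrightarrow{\alpha}\CT_PT_VA\xrightarrow{\gamma}\CT_PT_VA\xrightarrow{\beta}\CT_PA
\]
is a sequence of filtered maps, where the two ends are concentrated in filtration degree $0$. The composite therefore equals the map that it induces on $\gr_0$. That map is the excursion operator of $(V_0,\alpha,\beta,\gamma)$ on $\CT_PA$. It equals $f^M$, since $\alpha\in V_0$ and $V_0$ is a direct summand of $V|_{\LM^I}$.

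Now assume the hypothesis on $\pi_0(Z(G))$, which is inherited by $M$. By \cite[Theorem VIII.3.6, \S IX.5]{FS21}, the categories for $G$ and $M$ are products indexed by the connected components of the stacks of parameters. Moreover, on any finite set of components, $f$ agrees with a polynomial in excursion data. The first identity may be checked on one component for $G$ and one for $M$ at a time, so it follows for all $f$.

For the second identity, let $\eta\colon B\to\CT_{\overline P}\Eis_PB$ be the unit. The first identity and the naturality of $f^M$ give
\[
\CT_{\overline P}(f_{\Eis_PB})\circ\eta=f^M\circ\eta=\eta\circ f^M_B=\CT_{\overline P}\Eis_P(f^M_B)\circ\eta.
\]
By adjunction, $f_{\Eis_PB}=\Eis_P(f^M_B)$.
\end{proof}

\section{Cuspidal supports}\label{sec:cusp}

From now on, $\Lambda=\Qla$.

\subsection{Cuspidal sheaves}
Let $\cl D_\cusp\subset\cl D(\Bun_G,\Lambda)$ be the subcategory of cuspidal sheaves. By \cite[Theorem 1.3.2]{HHS24}, it is a direct factor, complementary to the subcategory generated by proper Eisenstein series. Its objects are both $!$- and $*$-extended from the semistable locus, and their stalks have vanishing proper Jacquet modules.

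The central idempotent defining $\cl D_\cusp$ gives an idempotent in the Bernstein center of each $G_b(E)$ with $b$ basic. Hence $\cl D_\cusp$ is a product of supercuspidal Bernstein blocks. In particular, the irreducible subquotients of the cohomology of a cuspidal sheaf are geometrically cuspidal. By Theorem \ref{thm:hecke}, \emph{the category $\cl D_\cusp$ is stable under Hecke operators}.

\begin{lem}\label{lem:reduce}
If there is a geometrically cuspidal representation with parameter $\lambda$, then there is one with $b=1$. Moreover, it suffices to prove Theorem \ref{B} for semisimple simply connected $G$.
\end{lem}

\begin{proof}
Let $\pi$ be such a representation of $G_b(E)$. Choose a nonzero representation $V$ of $\hG$ on which $Z(\hG)^\Gamma$ acts by the character for which $V*i^b_!\pi$ lies on the neutral component of $\Bun_G$. This object is cuspidal. It is nonzero, because $i^b_!\pi$ is a summand of $V^\vee*V*i^b_!\pi$. Every $f\in\cl Z^\spec(G,\Lambda)$ acts on it by $f(\lambda)$. So any irreducible subquotient $\pi_1$ of its cohomology proves the first claim.

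Let $G'$ be the simply connected cover of the derived group of $G$, and let $P'$ and $M'$ be the preimages of $P$ and $M$. Then $\Bun_{P'}=\Bun_P\times_{\Bun_M}\Bun_{M'}$. By base change, pullback to $\Bun_{G'}$ preserves cuspidality. Thus an irreducible subquotient of $\pi_1|_{G'(E)}$ is geometrically cuspidal. Its parameter $\lambda'$ is the image of $\lambda$ in ${}^LG'$ by \cite[Theorem IX.6.1]{FS21}. Finally, $\mfr c_\lambda=\mfr z\oplus\mfr c_{\lambda'}$.
\end{proof}

Until the end of \S\ref{ssc:proof}, we assume that $G$ is semisimple and simply connected. Then $b=1$ is the only basic class, and irreducible supercuspidal representations are projective and injective. So the compact objects of $\cl D_\cusp$ are the finite direct sums of shifts of geometrically cuspidal representations.

\subsection{The Atiyah class}\label{ssc:atiyah}
Let $(x,y)$ be the two legs on $\Div^2$ and let $i\colon\Div\to\Div^2$ be the diagonal. Write $\cl K\langle1\rangle=\cl K(1)[2]$, with the twist taken at the first leg. The restriction of the line bundle $\cl O(y)$ to the divisor $x$ is trivialized off the diagonal. Its first Chern class therefore refines to a map
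\[
\mathrm{cl}\colon i_*\Lambda\to\Lambda\langle1\rangle.
\]
On a geometric fiber, this is the cycle class of a classical point of the Fargues--Fontaine curve, and it generates the local cohomology at that point (cf.\ \cite{Far20}). Thus it gives $i^!\Lambda\langle1\rangle\cong\Lambda$ and identifies the dualizing complex of $\Div$ with $\Lambda\langle1\rangle$. The resulting trace $\int_x$ along the first leg satisfies $\int_x\mathrm{cl}=1$. In particular,
\begin{equation}\label{eq:nonzero}
c_1(\cl O(y)|_x)\ne0\quad\text{in }H^2(\Div^2,\Lambda(1)).
\end{equation}

Let $\cl K$ and $\cl K'$ be ULA sheaves on a stack over $\Div^2$. Then $i^!\cl K'\langle1\rangle\cong i^*\cl K'$. Hence a map $\cl K\to\cl K'\langle1\rangle$ together with a null-homotopy off the diagonal is the same as a map $g\colon i^*\cl K\to i^*\cl K'$. The underlying map is
\[
\Gys(g)\colon\ \cl K\to i_*i^*\cl K\xrightarrow{\ g\ }i_*i^*\cl K'=\cl K'\otimes i_*\Lambda\xrightarrow{\ \mathrm{cl}\ }\cl K'\langle1\rangle.
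\]

Now let $u\colon\cl S_V\to\cl S_{V'}\langle1\rangle$ be a map on the one-legged local Hecke stack, and let $W\in\Rep(\LG)$. Place $u$ at $x$ and $W$ at $y$. Fusion identifies both $\cl S_{V,x}\star\cl S_{W,y}$ and $\cl S_{W,y}\star\cl S_{V,x}$ with $\cl S_{V\boxtimes W}$. So we may form the commutator
\[
[u,W]=u\star1-1\star u\colon\ \cl S_{V\boxtimes W}\to\cl S_{V'\boxtimes W}\langle1\rangle.
\]
Off the diagonal, the local Hecke stack is a product, and both terms are canonically $u\boxtimes1$. This null-homotopy determines a map
\[
\Omega_W(u)\in\Hom_{\LG}(V\otimes W,V'\otimes W)\quad\text{with}\quad[u,W]=\Gys(\Omega_W(u)).
\]

The map $\Omega_W(u)$ is natural in $W$. The commutator with $\cl S_{W_1}\star\cl S_{W_2}$ is the sum of the commutators with the two factors. This identity respects the null-homotopies, because off the diagonal convolution is computed separately at $x$ and at $y$. Thus $\Omega_W(u)$ satisfies the Leibniz rule in $W$. By Tannakian duality, it is given by the action on $W$ of an element
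\[
\Omega(u)\in\bigl(\Hom(V,V')\otimes\hg\bigr)^{\LG}.
\]
For the same reasons, $\Omega$ commutes with composing $u$ with morphisms in $\Rep(\LG)$, and with convolving $u$ with a Satake sheaf at $x$.

\begin{prop}\label{prop:atiyah}
There is a map $a\colon\cl S_{\hg}\to\cl S_{\mathbf 1}\langle1\rangle$ such that
\[
[a,W]=\Gys(\act\colon\hg\otimes W\to W)\qquad\text{for all }W\in\Rep(\LG).
\]
\end{prop}

\begin{proof}
We first construct maps $e_V\colon\cl S_V\to\cl S_V\langle1\rangle$. For a vector bundle on a divisor, put $\mathsf p=c_1^2-2c_2$, the sum of the squares of the Chern roots. If two vector bundles are identified outside a closed locus, the difference of their classes $\mathsf p$ has a canonical refinement with supports in that locus. Indeed, let $\cl B$ be the stack over $\Div$ of vector bundles of the given rank on the divisor. Restriction along $\cl B\to\cl B\times_\Div\cl B$ is split surjective on cohomology, so $\mathrm{pr}_2^*\mathsf p-\mathrm{pr}_1^*\mathsf p$ lifts uniquely to relative cohomology.

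Consider the local Hecke stack with legs $(z,x)$. The sheaf $\cl S_{\mathbf1\boxtimes V}$ is supported on the closed substack where $\cl E_1\dashrightarrow\cl E_2$ is an isomorphism away from $x$. On this substack, $\mathsf p(\ad\cl E_2|_z)-\mathsf p(\ad\cl E_1|_z)$ is a class of degree $4$ with supports in $z=x$. Multiplication by it is a map
\[
\cl S_{\mathbf1\boxtimes V}\to i_*i^!\cl S_{\mathbf1\boxtimes V}(2)[4]=i_*\cl S_V\langle1\rangle.
\]
We define $e_V$ by adjunction. The construction commutes with any pullback under which the sheaf remains ULA.

Next we compute a commutator. Let $\nu$ be the sum of the positive coroots, and let $\nu'$ be its component in one $E$-simple factor of $G$. Both are cocharacters of a maximal split torus $A_0$. Let $V$ and $W$ be the irreducible representations of $\LG$ whose Satake sheaves are the intersection complexes for $\nu$ and $\nu'$. Let $t$ be the map from $\Div^2$ to the two-legged local Hecke stack given by the modification $\cl O\dashrightarrow\cl O(\nu x+\nu'y)$ of $A_0$-bundles.

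The map $t$ lands in the open stratum of the support of $\cl S_{V\boxtimes W}$. There this sheaf is invertible and both convolution morphisms are isomorphisms. So $t^*(e_V\star1)$ and $t^*(1\star e_V)$ are, in some order, the values of $e_V$ on $\cl E\dashrightarrow\cl E(\nu x)$ for $\cl E=\cl O$ and $\cl E=\cl O(\nu'y)$.

For an $A_0$-bundle $\cl E$, the bundle $\ad\cl E$ is the sum of a trivial bundle and line bundles $\cl E_\alpha$ indexed by the absolute roots. The refinement above is also unique for the universal pair of $A_0$-bundles, so it may be computed by factoring each difference of squares. The refined class is therefore
\[
\sum_\alpha\Bigl(2c_1(\cl E_\alpha|_z)+\langle\alpha,\nu\rangle\,c_1(\cl O(x)|_z)\Bigr)\cdot\langle\alpha,\nu\rangle\,\mathrm{cl}.
\]
The value of $e_V$ is the coefficient of $\mathrm{cl}$, restricted to $z=x$. Subtracting the two values gives
\[
t^*[e_V,W]=\pm2\sum_\alpha\langle\alpha,\nu\rangle\langle\alpha,\nu'\rangle\cdot c_1(\cl O(y)|_x).
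\]
The sum is positive, so $[e_V,W]\ne0$ by \eqref{eq:nonzero}.

View $\Omega(e_V)$ as a map $V\otimes V^\vee\to\hg$. The representation $\hg$ of $\LG$ is a sum of pairwise non-isomorphic irreducibles, one for each $E$-simple factor of $G$. Only the summand for the chosen factor acts on $W$. So $\Omega(e_V)$ has a nonzero component in every summand, and is surjective. Choose an equivariant section $\iota$, and let $a$ be the composite
\[
\cl S_{\hg}\xrightarrow{\ \iota\ }\cl S_V\star\cl S_{V^\vee}\xrightarrow{e_V\star1}\cl S_V\star\cl S_{V^\vee}\langle1\rangle\xrightarrow{\ \mathrm{ev}\ }\cl S_{\mathbf1}\langle1\rangle.
\]
Then $\Omega(a)=\Omega(e_V)\circ\iota$ is the identity of $\hg$, which is the assertion.
\end{proof}

\subsection{Vector fields}
Fix a connected component $X=\operatorname{Spec}O$ of $Z^1(W_E,\hG)$. It is of finite type over $\Lambda$. Let $\cl C$ be the category of compact cuspidal sheaves in the corresponding summand of $\cl D(\Bun_G,\Lambda)$. It is stable under $V*(-)$ for every representation $V$ of $\hG$.

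The group $W_E$ acts on $\hg\otimes O$ through the universal parameter. Put
\[
\cl J=(\hg\otimes O)^{I_E}.
\]
Choose $Y\in\Rep(\LG)$ and a $\hG$-equivariant surjection of $O$-modules $\Phi\colon Y\otimes O\to\cl J$. We regard $Y$ as a vector bundle on $[X/\hG]$ with \emph{trivial} $W_E$-action. There is a unique cocycle of $W_E$ with values in $\Hom_O(Y\otimes O,\cl J)$ that vanishes on $I_E$ and sends $\Fr$ to $\Phi$. It defines a map
\[
\theta\colon Y[-1]\to\hg
\]
of $W_E$-equivariant perfect complexes on $[X/\hG]$. One may think of $\theta$ as a family of vector fields on $X$ that move only the Frobenius element. It becomes zero when the $W_E$-action is forgotten.

For $A\in\cl C$, the spectral action and Proposition \ref{prop:atiyah} give maps on $\Bun_G\times\Div$
\[
(Y[-1]*A)\boxtimes\Lambda\xrightarrow{\ \theta_A\ }T_{\hg}A\xrightarrow{\ a\ }A\boxtimes\Lambda\langle1\rangle.
\]
Applying $\int_x$, we obtain a natural map
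\[
\partial_A\colon Y[-1]*A\to A.
\]
The same formula, with $y$ as a parameter, defines $\partial$ on $W_E$-equivariant objects such as $T_WA$. It satisfies $\partial_{A\boxtimes L}=\partial_A\boxtimes1$ and commutes with forgetting the $W_E$-action.

\begin{lem}\label{lem:comm}
For $A\in\cl C$ and $W\in\Rep(\LG)$, we have
\[
\partial_{T_WA}-T_W(\partial_A)=\pm\act\circ(\theta\otimes1_W)
\]
as maps $Y[-1]*T_WA\to T_WA$ on $\Bun_G\times\Div$. Here the symmetry of the tensor product is used to move $Y[-1]$ past $W$.
\end{lem}

\begin{proof}
The passage from a kernel on the Hecke stack to a Hecke functor is monoidal and linear over $\cl D(\Div^2,\Lambda)$. So Proposition \ref{prop:atiyah} gives
\[
a_{T_WA}-T_W(a_A)=\pm\Gys(\act)\colon\ T_{\hg\boxtimes W}A\to T_WA\langle1\rangle
\]
on $\Bun_G\times\Div^2$, the sign depending only on the order of convolution. The map $\theta$ at $x$ commutes with $T_W$ at $y$, because it comes from the spectral action. The trace $\int_x$ commutes with $T_W$ by base change. So precomposing with $\theta$ and applying $\int_x$ turns the left side into $\partial_{T_WA}-T_W(\partial_A)$. The right side becomes $\pm\int_x\Gys(\act\circ(\theta\otimes1_W))$. Since $\int_x\mathrm{cl}=1$, this is $\pm\act\circ(\theta\otimes1_W)$.
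\end{proof}

\begin{lem}\label{lem:nilp}
We have $\partial_A=0$ for every $A\in\cl C$.
\end{lem}

\begin{proof}
Put $Y'=Y[-1]$, and let $\sigma$ be the symmetry of $Y'\otimes Y'$. Take $W=Y$ in Lemma \ref{lem:comm} and forget the $W_E$-action, which kills $\theta$. After a shift, this gives $\partial_{Y'*B}=(Y'*\partial_B)\circ\sigma$ for all $B\in\cl C$. Naturality gives $\partial_B\circ\partial_{Y'*B}=\partial_B\circ(Y'*\partial_B)$. Hence the latter map is invariant under $\sigma$.

It follows that the iterate
\[
\partial^{(k)}_A=\partial_A\circ(Y'*\partial_A)\circ\dots\circ(Y'^{\otimes(k-1)}*\partial_A)\colon\ Y'^{\otimes k}*A\to A
\]
is invariant under the symmetric group on $k$ letters. So it factors through the action of $\operatorname{Sym}^k(Y')=(\bigwedge^kY)[-k]$, and it vanishes for $k>\dim Y$.

We may assume that $A$ is an irreducible representation. If $\partial_A\ne0$, then $\partial_A$ is a split epimorphism, because $Y'*A$ is a direct sum of shifts of irreducibles with no extensions between them. Then $\partial_A^{(k)}$ is a composite of split epimorphisms for every $k$. This is a contradiction.
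\end{proof}

\begin{prop}\label{prop:vanish}
For every $A\in\cl C$, the equivariant map $\theta_A$ is zero.
\end{prop}

\begin{proof}
Take $W=\hg$. The underlying object of $T_WA$ lies in $\cl C$. Its isotypic decomposition shows that $T_WA$ is a finite direct sum of objects $\pi\boxtimes L$ with $\pi\in\cl C$ irreducible. By Lemma \ref{lem:nilp}, both $\partial_{T_WA}$ and $T_W(\partial_A)$ vanish as maps on $\Bun_G\times\Div$. By Lemma \ref{lem:comm}, the map $\act\circ(\theta\otimes1_W)$ acts by zero on $A$.

Apply $T_{W^\vee}$ at the same leg, and precompose with the coevaluation. We find that $\theta_A$ followed by $T_{\hg}A\to T_{W^\vee\otimes W}A$ is zero. The map $\ad\colon\hg\to W^\vee\otimes W$ is a split injection in $\Rep(\LG)$, so $\theta_A=0$.
\end{proof}

\subsection{Proof of Theorem \ref{B}}\label{ssc:proof}
Let $\pi$ be geometrically cuspidal with parameter $\lambda$, and let $X$ be the component containing $\lambda$. We must show that $\mfr c_\lambda=0$.

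\smallskip
\emph{Step 1. There are an algebraically closed field $K\supset\Lambda$ and a point $\varphi\in X(K)$ with semisimplification $\lambda$ such that}
\begin{equation}\label{eq:point}
\operatorname{im}(\cl J\to\hg_K)\subset(\Ad\varphi(\Fr)-1)\,\hg_K.
\end{equation}

The modules $V\otimes O$, for $V\in\Rep(\hG)$, are compact projective generators of the category of $\hG$-equivariant $O$-modules. So there is such a module $\cl M$ with
\[
\Hom(V*\pi,\pi)=\Hom_O(V\otimes O,\cl M)^{\hG},
\]
naturally for equivariant $O$-linear maps between the $V\otimes O$. The identity of $\pi$ shows that $\cl M\ne0$. The maximal ideal $\mfr m_\lambda\subset O^{\hG}$ kills $\pi$, hence every $V*\pi$, hence $\cl M$.

Apply Proposition \ref{prop:vanish} to $A=V*\pi$, and restrict the equivariance to the subgroup generated by $\Fr$. It says that $\Phi\colon Y*A\to\hg*A$ factors through $\Fr-1\colon\hg*A\to\hg*A$. So every equivariant $O$-linear map $\hg\otimes V\otimes O\to\cl M$ that kills the image of $\Fr-1$ also kills the image of $\Phi$. Now let $V$ vary. Since $\Hom_O(\hg\otimes O,\cl M)$ is an algebraic representation of $\hG$, the same holds without equivariance: every $O$-linear map $\hg\otimes O\to\cl M$ that kills the image of $\Fr-1$ kills $\cl J$.

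Choose an associated prime $\mfr n$ of $\cl M$. It contains $\mfr m_\lambda$, and $O/\mfr n$ embeds in $\cl M$. After clearing denominators, we see that every linear form on $\hg\otimes\operatorname{Frac}(O/\mfr n)$ that kills the image of $\Fr-1$ kills the image of $\cl J$. This is \eqref{eq:point}, with $K$ an algebraic closure of $\operatorname{Frac}(O/\mfr n)$.

\smallskip
\emph{Step 2. After conjugating $\varphi$, the left side of \eqref{eq:point} contains $\mfr c_\lambda$.}

We use the description of $X$ by Weil--Deligne parameters $(\varphi_0,N)$, normalized by $\varphi_0(\Fr)=\varphi(\Fr)$ \cite[\S VIII.2]{FS21}. Then $\cl J$ consists of the sections that are fixed by the finite group $\varphi_0(I_E)$ and commute with $N$. The inclusion \eqref{eq:point} is invariant under conjugation. So by the Jordan decomposition, we may assume that
\[
\varphi_0|_{I_E}=\lambda|_{I_E},\qquad\varphi_0(\Fr)=v\lambda(\Fr)\quad\text{with }v\in S_\lambda(K)\text{ unipotent}.
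\]

Let $R$ be the completed local ring of $X_K$ at $\varphi$, and let $(\tilde\varphi_0,\tilde N)$ be the universal parameter over $R$. Since $R$ is flat over $O$, the module $\cl J\otimes_OR$ consists of the elements of $\hg\otimes R$ that are fixed by $\tilde\varphi_0(I_E)$ and commute with $\tilde N$.

We normalize $\tilde\varphi_0$ by conjugating with elements of $\hG(R)$ that are congruent to $1$. Homomorphisms from a finite group are rigid in characteristic zero, so we may assume that $\tilde\varphi_0|_{I_E}=\lambda|_{I_E}$. Then $\tilde\varphi_0(\Fr)\in H(R)\lambda(\Fr)$, where $H$ is the identity component of the centralizer of $\lambda(I_E)$. The map
\[
H\times S_\lambda^\circ\to H\lambda(\Fr),\qquad(h,v')\mapsto hv'\lambda(\Fr)h^{-1},
\]
is smooth at $(1,v)$, because $1-\Ad(v\lambda(\Fr))$ is invertible on $\Lie H/\Lie S_\lambda$. So we may also assume that $\tilde\varphi_0(\Fr)=\tilde v\lambda(\Fr)$ with $\tilde v\in S_\lambda(R)$ lifting $v$.

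The element $\tilde N\in\Lie H\otimes R$ satisfies $\Ad(\tilde v\lambda(\Fr))\tilde N=|\Fr|\tilde N$. The operator $\Ad\tilde v$ preserves the eigenspaces of $\Ad\lambda(\Fr)$ on $\Lie H$, and it is unipotent modulo the maximal ideal. So $\Ad(\tilde v\lambda(\Fr))-|\Fr|$ is invertible on every eigenspace other than $\mfr v_\lambda$. Hence $\tilde N\in\mfr v_\lambda\otimes R$. By the definition of $\mfr c_\lambda$, we get $\mfr c_\lambda\subset\cl J\otimes_OR$, which proves the claim.

\smallskip
\emph{Step 3. Conclusion.} The subspace $\mfr c_\lambda$ is stable under the reductive group $S_\lambda$ and under the semisimple element $\lambda(\Fr)$, which commutes with $S_\lambda$. So it has a complement in $\hg$ that is stable under both. Projecting \eqref{eq:point} along this complement and using Step 2, we find that $\Ad\varphi(\Fr)-1$ is surjective on $\mfr c_\lambda\otimes K$. On this space it equals $\Ad v-1$, which is nilpotent. Therefore $\mfr c_\lambda=0$. By Lemma \ref{lem:reduce}, Theorem \ref{B} follows. \qed

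\subsection{Consequences}
We return to an arbitrary quasi-split $G$. The \emph{cuspidal support} of a semisimple parameter is the conjugacy class of Levi subgroups $M$ such that it comes from a supercuspidal parameter of $M$ \cite[\S3.1]{Tak24}.

\begin{cor}\label{cor:main}
\leavevmode
\begin{enumerate}
\item Let $b$ be basic and let $\pi$ be an irreducible representation of $G_b(E)$ with generic parameter $\lambda$. If $P$ is minimal among the parabolic subgroups with $\CT_P(i^b_!\pi)\ne0$, then its Levi subgroup $M$ is the cuspidal support of $\lambda$.
\item In each connected component of $\Par_\LG$, there are only finitely many semisimple $\lambda$ with $\mfr c_\lambda=\mfr z$, up to unramified twists by $Z(\hG)^{\Gamma,\circ}$.
\item If a connected component of $\Par_\LG$ contains no discrete parameter, then the corresponding summand of $\cl D(\Bun_G,\Qla)$ has no nonzero cuspidal object. It is therefore generated by proper Eisenstein series.
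\end{enumerate}
\end{cor}

\begin{proof}
(1) By transitivity of constant terms \cite[Lemma 4.17]{HI24}, the sheaf $\CT_P(i^b_!\pi)$ is cuspidal on $\Bun_M$. Let $\mu$ be the parameter of an irreducible subquotient of its cohomology. By Theorem \ref{A}, we have $f^M(\mu)=f(\lambda)$ for all $f$, so $\mu$ maps to $\lambda$. Then $\mu$ is generic for $M$, and it is supercuspidal by Theorem \ref{B}.

(2) The semisimple parameters in the component are the unramified twists $\lambda_t$ of a fixed supercuspidal parameter of some $M$, where $t$ runs over $T=Z(\widehat M)^{\Gamma,\circ}$ \cite[\S3.1]{Tak24}. We have $T\subset S_{\lambda_t}$. If $\mfr c_{\lambda_t}=\mfr z$, then the weights of $T$ on $\mfr v_{\lambda_t}$ rationally span the characters of $T/Z(\hG)^{\Gamma,\circ}$. A weight $\alpha$ of $\hg$ occurs in $\mfr v_{\lambda_t}$ only if $\alpha(t)$ lies in a finite set independent of $t$. This gives the claim.

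(3) If there is a nonzero cuspidal object, then the component contains some $\lambda$ with $\mfr c_\lambda=\mfr z$. Let $H$ be the connected centralizer of $\lambda(I_E)$. The $\lambda(\Fr)$-fixed part of the center of $\Lie H$ lies in $\mfr c_\lambda$, so it equals $\mfr z$. Choose $F\in H\lambda(\Fr)$ preserving a pinning of $H$. Then $\lambda|_{I_E}$, $F$ and the principal $\mathrm{SL}_2$ of the pinning define a parameter whose centralizer has Lie algebra $\mfr z$. This parameter is discrete. It lies in the component of $\lambda$, as one sees by scaling its monodromy to zero and then moving Frobenius inside $H\lambda(\Fr)$.
\end{proof}

Finally, the stability of $\cl D_\cusp$ under Hecke operators removes the hypothesis from the arguments of \cite[\S3.2]{Tak24}. The next proposition records them in a general form.

\begin{prop}\label{prop:classical}
The conjecture holds for $G=\mathrm{GL}_n$. It also holds if $E$ is $p$-adic, the refined local Langlands correspondence \cite[Conjecture G]{Kal16} holds for $G$, and the following conditions are satisfied for every discrete parameter $\phi$.
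\begin{enumerate}
\item If $\phi$ is nontrivial on $\mathrm{SL}_2$, then $\Pi_\phi(G)$ has a non-supercuspidal member.
\item If $\phi$ is trivial on $\mathrm{SL}_2$, then the members of its packets have supercuspidal Fargues--Scholze parameters.
\end{enumerate}
\end{prop}

\begin{proof}
For $\mathrm{GL}_n$, we may take $b=1$ by Lemma \ref{lem:reduce}. Supercuspidal representations of $\mathrm{GL}_n(E)$ have irreducible parameters by \cite[Theorem IX.7.4]{FS21}.

In the second case, let $\rho\in\Pi_\phi(G_b)$ be geometrically cuspidal. It is supercuspidal, so $\phi$ is discrete. By (2), it suffices to show that $\phi$ is trivial on $\mathrm{SL}_2$. Suppose not, and choose a non-supercuspidal $\pi\in\Pi_\phi(G)$.

For $\pi'\in\Pi_\phi(G)$, let $\delta_{\pi',\rho}$ be the representation of $S_\phi$ attached to $(\pi',\rho)$ in \cite{HKW22}. Choose an irreducible representation $r_\mu$ of $\hG$ with $\Hom_{S_\phi}(\delta_{\pi,\rho},r_\mu)\ne0$. Comparing central characters gives $b\in B(G,\mu)$. By \cite[Theorem 1.0.2]{HKW22}, the Euler characteristic of the stalk at $1$ of the corresponding Hecke translate of $i^b_*\rho$ has, up to sign, the same character on elliptic elements as
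\[
\sum_{\pi'\in\Pi_\phi(G)}\dim\Hom_{S_\phi}(\delta_{\pi',\rho},r_\mu)\,\pi'.
\]
That Hecke translate is cuspidal, so the Euler characteristic involves only supercuspidal representations. This contradicts the linear independence of discrete series characters on the elliptic set.
\end{proof}

\end{document}
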